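\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\1}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pbb}{\mathbb P}
\newcommand{\bE}{\overline{\mathbb E}}
\newcommand{\bP}{\overline{\mathbb P}}
\newcommand{\T}{\mathsf T}
\newcommand{\Fs}{F^{\mathrm{sph}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Gaussian maxima and near-critical SK variance]{Sharp Tails of Gaussian Maxima and the SK Free-Energy Variance from Criticality to the $N^{-1/6}$ Threshold}
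\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 82B44, 60G15; Secondary 60B20, 60F10}
\keywords{Gaussian maxima, Sherrington--Kirkpatrick model, free energy, Tracy--Widom law, Airy point process, orthogonal group}

\begin{document}

\begin{abstract}
We strengthen two recent theorems of Y.~Chen. First, we give an upper tail bound for Gaussian maxima that has no error term, holds at every deviation level, and has the optimal exponent throughout.

Second, we study the free energy $F_N(\beta)$ of the Sherrington--Kirkpatrick model near its critical point $\beta=1$. Put $b=N^{1/3}(\beta-1)$. For fixed $b$ we prove
\[
\Var F_N(\beta)=\tfrac16\log N+V(b)+o(1),
\]
where $V$ is expressed through the Airy point process. When $b\to\infty$ and $\beta-1=o(N^{-1/6})$, we prove
\[
\Var F_N(\beta)=\tfrac16\log N+\bigl(\tfrac14\Var(\mathrm{TW}_1)+o(1)\bigr)b^2,
\]
and the fluctuations are Tracy--Widom once $b\gg\sqrt{\log N}$. The Tracy--Widom law was previously known only for $\beta-1=o(N^{-1/4})$. The exponent $1/6$ is a true threshold. Below it the Gibbs measure condenses on the top eigenvector of the disorder. At it the variance has order $N^{1/3}$. Above it the top eigenvalue no longer describes the free energy. The proof combines convexity in the eigenvalues with a commutator inequality on the orthogonal group.
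\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The maximum of a Gaussian vector and the free energy of a spin glass are both convex functions of the underlying Gaussian variables. Y.~Chen \cite{YC} recently used this fact to find a moderate deviation exponent for the first and the critical variance of the second. We improve both results. Most of our work concerns the spin glass, where we use convexity in the eigenvalues of the disorder together with analysis on the group of its eigenvectors.

\textbf{Gaussian maxima.}
Let $(X_1,\dots,X_N)$ be a centered Gaussian vector with $\Var X_i\le1$, and put $X_*=\max_iX_i$. Ding, Eldan and Zhai \cite{DEZ} asked how much the usual concentration exponent improves when $\E X_*\ge\alpha\sqrt{\log N}$. By \cite[Theorem~1]{YC}, a deviation of size $\kappa\sqrt{\log N}$ has probability at most $N^{-\kappa^2/(2-\alpha^2)+o(1)}$, provided that $\E X_*+\kappa\sqrt{\log N}\le\sqrt{2\log N}$. Our first result removes the error term and the proviso.

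\begin{theorem}\label{thm:max}
Let $N\ge2$ and $\alpha\in(0,\sqrt2)$, and suppose that $\E X_*\ge\alpha\sqrt{\log N}$. Then $\Var X_*\le1-\alpha^2/2$, and for every $\kappa>0$,
\[
\Pbb\bigl(X_*\ge\E X_*+\kappa\sqrt{\log N}\bigr)\le N^{-\mathcal E(\alpha,\kappa)},\qquad
\mathcal E(\alpha,\kappa)=
\begin{cases}
\kappa^2/(2-\alpha^2),&\alpha+\kappa\le2/\alpha,\\
(\alpha+\kappa)^2/2-1,&\alpha+\kappa>2/\alpha.
\end{cases}
\]
For no pair $(\alpha,\kappa)$ can the exponent be increased.
\end{theorem}

\textbf{Near-critical SK free energy.}
Let $W$ be an $N\times N$ GOE matrix, with $\Var W_{ij}=(1+\delta_{ij})/N$. The Sherrington--Kirkpatrick (SK) Hamiltonian and free energy are
\[
H(\sigma)=\tfrac12\,\sigma\cdot W\sigma,\qquad
F_N(\beta)=\log\Bigl(2^{-N}\sum_{\sigma\in\{-1,1\}^N}e^{\beta H(\sigma)}\Bigr),
\]
and $\la\cdot\ra$ is the Gibbs average. The critical point is $\beta=1$. It corresponds to $\beta_c=1/\sqrt2$ in \cite{YC}, where the free energy differs from ours by the constant $N\log2$. Let $\lambda=(\lambda_1>\dots>\lambda_N)$ be the eigenvalues of $W$ and $u_1,\dots,u_N$ its unit eigenvectors. We allow $\beta$ to depend on $N$, and write
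\[
b_N=N^{1/3}(\beta-1),\qquad\chi_j=N^{2/3}(\lambda_j-2).
\]
The variable $\chi_1$ converges to the Tracy--Widom law $\mathrm{TW}_1$, whose variance we denote by $v$.

For fixed $\beta<1$ the fluctuations of $F_N$ are Gaussian and of order one \cite{ALR}. For fixed $\beta>1$ the variance was recently shown to have order $N^{1/3}$ \cite{OAI}, after progress in \cite{AL}. At the critical point Aspelmeier \cite{Asp} predicted
\begin{equation}\label{eq:known}
\Var F_N(1)=\tfrac16\log N+O(1).
\end{equation}
Following work of Chen and Lam \cite{CL}, Dey and Kang \cite{DK} and Schertzer \cite{Sch}, this was proved by Du and Huang \cite{DH}, and by another method in \cite[Theorem~3]{YC}. Tierz \cite{Tie} extended the upper bound to bounded $b_N$. He also announced, for a paper in preparation, that the $O(1)$ term in \eqref{eq:known} converges.

On the low-temperature side, the closest result is that of Cheng, Liu, Shao and Xu \cite{CLSX}. Extending the method of \cite{DH}, they show that the ratio of the Ising and spherical partition functions tends to $1$ when $b_N\ge c\sqrt{\log N}$ and $\beta-1=o(N^{-1/4})$. This transfers the limit laws of the spherical model \cite{Lan,JKOP} to $F_N$. Their comparison has an error $N(\beta-1)^4$, so it stops at $N^{-1/4}$.

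Our second result follows the variance from the critical point until it reaches the low-temperature order $N^{1/3}$.

\begin{theorem}\label{thm:var}
Let $V:\R\to\R$ be the function defined in \eqref{eq:V}.
\begin{enumerate}
\item[(i)] If $b_N\to b\in\R$, then
\[
\Var F_N(\beta)=\tfrac16\log N+V(b)+o(1).
\]
\item[(ii)] If $b_N\to\infty$ and $\beta-1=o(N^{-1/6})$, then
\[
\Var F_N(\beta)=\tfrac16\log N+\Bigl(\frac v4+o(1)\Bigr)b_N^2 .
\]
If in addition $b_N/\sqrt{\log N}\to\infty$, then $\Var(F_N-\frac12b_N\chi_1)=o(b_N^2)$. In particular, $2(F_N-\E F_N)/b_N$ converges in law to $\mathrm{TW}_1-\E\,\mathrm{TW}_1$.
\item[(iii)] If $\beta-1\asymp N^{-1/6}$, then $\Var F_N(\beta)\asymp N^{1/3}$.
\end{enumerate}
\end{theorem}

The range in (ii) is the exact range in which the top eigenvalue governs the free energy.

\begin{theorem}\label{thm:sharp}
Let $\beta=1+\tau$ with $N^{-1/4}\le\tau\to0$.
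\begin{enumerate}
\item[(i)] If $\tau N^{1/6}\to0$, then $\E\la(\sigma\cdot u_1)^2\ra=(1+o(1))N\tau$.
\item[(ii)] If $\tau\asymp N^{-1/6}$, then $\E\Var(F_N\mid\lambda)\asymp b_N^2$.
\item[(iii)] If $\tau N^{1/6}\to\infty$, then $\E\la(\sigma\cdot u_j)^2\ra=o(N\tau)$ for every fixed $j$, and $\Var\E[F_N\mid\lambda]=o(b_N^2)$.
\end{enumerate}
Consequently, $\Var(F_N-\frac12b_N\chi_1)=o(b_N^2)$ if and only if $\tau=o(N^{-1/6})$.
\end{theorem}

\begin{remark}
We do not determine the order of the variance when $N^{-1/6}\ll\beta-1\ll1$. We expect $N^{1/3}$, but our proof gives only $O(N(\beta-1)^4)$ there. We also have no closed form for $V$. The exponent $1/6$ appears in the heuristic count of replica symmetry breaking steps at finite size in \cite{ABMM}.
\end{remark}

The main idea is to condition on the eigenvalues and regard $F_N$ as a function on $SO(N)$. Its Dirichlet form can be computed exactly, and the leading terms cancel against the cavity equation. The eigenvectors therefore produce fluctuations of size at most $\sqrt N\tau^2$. On the other hand, if the Gibbs measure condensed on $u_2$, then exchanging $u_1$ and $u_2$ would raise $F_N$ by an amount of order $N^{1/3}\tau$. This is impossible when $\sqrt N\tau^2\ll N^{1/3}\tau$, that is, when $\tau\ll N^{-1/6}$. A commutator inequality makes the argument work for all the leading eigenvectors at once, and convexity in $\lambda$ then identifies the fluctuations. For the converse we compute the covariance of $F_N$ with the $\ell^4$ norm of an eigenvector.

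Section~\ref{sec:max} contains the proof of Theorem~\ref{thm:max}. In Section~\ref{sec:sk}, after some preliminaries, we estimate the effect of the eigenvectors (Section~\ref{sub:vec}), compute the spherical variance (Section~\ref{sub:sph}), prove condensation (Section~\ref{sub:cond}), and show that the threshold is sharp (Section~\ref{sub:sharp}).

\section{Moderate deviations for Gaussian maxima}\label{sec:max}

We apply to the maximum the convexity principle that \cite{YC} applies to the SK model.

\begin{theorem}[W.-K. Chen {\cite[Theorem~1]{WKC}}]\label{thm:WKC}
Let $Y$ be a convex function of a standard Gaussian vector, with $\E e^{sY}<\infty$ for all $s>0$. Then $\mathcal K(s)=s^{-1}\log\E e^{sY}$, extended by $\mathcal K(0)=\E Y$, is convex.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
Take $Y=X_*$, and put $\ell=\sqrt{\log N}$ and $s_*=2\ell/\alpha$. Since $\E e^{sX_*}\le Ne^{s^2/2}$, we have $\mathcal K(s_*)\le\alpha\ell/2+\ell/\alpha$, whereas $\mathcal K(0)\ge\alpha\ell$. The chord of $\mathcal K$ over $[0,s_*]$ thus has slope at most $(2-\alpha^2)/4$, and
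\[
\log\E e^{s(X_*-\E X_*)}\le\tfrac14(2-\alpha^2)s^2,\qquad0\le s\le s_*.
\]
Letting $s\downarrow0$ bounds the variance. If $\alpha+\kappa\le2/\alpha$, then $s=2\kappa\ell/(2-\alpha^2)$ is at most $s_*$, and Markov's inequality gives the tail bound. Otherwise we use the union bound at level $(\alpha+\kappa)\ell$.

For optimality take, as in \cite{YC}, $X_i=\sqrt{1-\rho}\,g_0+\sqrt\rho\,g_i$ with independent standard Gaussians. For large $N$ we may choose $\rho=\alpha^2/2+o(1)$ so that $\E X_*=\alpha\ell$. Put $g_*=\max_{i\ge1}g_i$. The deviation occurs on
\[
\{g_*\ge\E g_*-2\}\cap\{\sqrt{1-\rho}\,g_0\ge\kappa\ell+2\},
\]
which has probability $N^{-\kappa^2/(2-\alpha^2)+o(1)}$. If $x=\alpha+\kappa>2/\alpha$, it also occurs on $\{g_*\ge\sqrt\rho\,x\ell\}\cap\{g_0\ge\sqrt{1-\rho}\,x\ell\}$, which has probability $N^{1-x^2/2+o(1)}$.
\end{proof}

\section{Near-critical SK free energy fluctuations}\label{sec:sk}

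Throughout, $N$ is large and $F=F_N(\beta)$. We write $\|\cdot\|_p$ for the $L^p$ norm, $\|\cdot\|_F$ for the Frobenius norm, and $O_*(1)$ for a random variable that is bounded in every $L^p$, uniformly in $N$. We realize $W=U\diag(\lambda)U^\T$, where $U=(u_1,\dots,u_N)$ is Haar distributed on $SO(N)$ and independent of $\lambda$. The symbols $\bE$ and $\bP$ refer to $U$ alone.

\subsection{Preliminaries}\label{sub:prelim}

Let $s(z)=N^{-1}\sum_j(z-\lambda_j)^{-1}$, and let $m(z)=(z-\sqrt{z^2-4})/2$ be its semicircle counterpart. With $z=2+N^{-2/3}w$, set
\[
G(w)=N^{1/3}(s(z)-1)=\sum_j\frac1{w-\chi_j}-N^{1/3},\qquad S(w)=N^{1/3}(s(z)-m(z)).
\]
We use the following known facts.
\begin{enumerate}
\item[(R1)] There is $\eta_0>0$ such that $\|s(z)-m(z)\|_p\le C_p/(N\im z)$ whenever $0<\im z\le\eta_0$ and $|\re z|\le2+\im z$ \cite[Theorem~1.1 and Remark~1.3]{BMP}.
\item[(R2)] $\Pbb(\|W\|\ge2+tN^{-2/3})\le Ce^{-ct}$ for $t\ge0$ (\cite{LR}, and Gaussian concentration for $t\ge N^{2/3}$).
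\item[(R3)] For each $k$, $(\chi_1,\dots,\chi_k)$ converges in law to the first $k$ points of the $\mathrm{Airy}_1$ point process $\xi_1>\xi_2>\cdots$ \cite{RRV}.
\item[(R4)] On $SO(N)$ with the Frobenius metric, $\Var f\le CN^{-1}\bE|\nabla f|^2$, and $\bP(|f-\bE f|\ge t)\le2e^{-cNt^2}$ if $f$ is $1$-Lipschitz \cite[Chapter~5]{Mec}.
\end{enumerate}
Integration by parts in the eigenvalue density gives the loop equation: for smooth $Y(\lambda)$ with polynomially bounded derivatives,
\begin{equation}\label{eq:loop}
\E\Bigl[\Bigl(s^2-zs+1-\frac{s'}N\Bigr)Y\Bigr]=-\frac2{N^2}\,\E\sum_j\frac{\partial_{\lambda_j}Y}{z-\lambda_j}.
\end{equation}

The bound in (R1) also holds for $\eta=\im z>\eta_0$. Indeed, Gaussian concentration gives $\|s-\E s\|_p\le C_p/(N\eta^2)$. Then \eqref{eq:loop} with $Y=1$ gives $(\E s-m)(\E s-1/m)=O(1/(N\eta^2))$, and $|\E s-1/m|\ge\eta$. Together with Cauchy's formula this yields
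\begin{equation}\label{eq:S}
\|S^{(k)}(w)\|_p\le C_{p,k}T^{-1-k}\qquad\text{for }|w\mp iT|\le T/4,\quad T>0.
\end{equation}
In particular, $G(i)=O_*(1)$ and $\sum_j(1+\chi_j^2)^{-1}=-\im G(i)=O_*(1)$.

Let $\gamma_j$ be the point above which the semicircle law has mass $(j-\frac12)/N$, and put $\hat\jmath=\min(j,N+1-j)$. We need a form of rigidity with no logarithm of $N$ at the edge.

\begin{lemma}\label{lem:rigid}
For all $j$ and $p$, $\|\lambda_j-\gamma_j\|_p\le C_pN^{-2/3}\hat\jmath^{-1/3}\log(1+\hat\jmath)$.
\end{lemma}

\begin{proof}
Let $\mathcal N(t)=\#\{j:\chi_j\ge-t\}$, and let $n(t)\asymp t^{3/2}$ be its semicircle counterpart. We claim that
\begin{equation}\label{eq:count}
\|\mathcal N(t)-n(t)\|_p\le C_p\log(2+t),\qquad0\le t\le3N^{2/3}.
\end{equation}
For $t\le4$ this follows from $\mathcal N(4)\le(17+(\chi_1)_+^2)\sum_j(1+\chi_j^2)^{-1}$. For $t>4$, bound $\1_{[-t,-1]}$ from above and below by smooth functions $h$ that rise on an interval of length $t^{-1/2}$ next to $-t$ and fall on an interval of length one next to $-1$. Apply the Helffer--Sj\"ostrand formula with cutoff at height $t$, integrating by parts above height $t^{-1/2}$. Since $\|S(x+iy)\|_p\le C_p/y$ on the support of $h$, the $L^p$ distance between $\sum_jh(\chi_j)$ and its semicircle value is at most
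\[
C_p\Bigl(t^{-1/2}\!\int|h''|+\Bigl(1+\int_{t^{-1/2}}^{2t}\frac{dy}y\Bigr)\int|h'|+t^{-1}\!\int|h|\Bigr)\le C_p\log t.
\]
The smoothing changes the semicircle value by $O(1)$, so \eqref{eq:count} follows.

By symmetry assume $j=\hat\jmath$, and put $t_j=N^{2/3}(2-\gamma_j)\asymp j^{2/3}$. If $\chi_j$ lies beyond $-t_j\pm\delta$, where $\delta\ge Cj^{-1/3}$ and $t_j\mp\delta\in[0,3N^{2/3}]$, then $|\mathcal N-n|\ge c\delta(t_j+\delta)^{1/2}$ at $t_j\mp\delta$. By \eqref{eq:count} this has probability at most $C_p(\log(1+j)/(\delta j^{1/3}))^p$. For larger $\delta$ the same bound follows from monotonicity and (R2).
\end{proof}

Call $\lambda$ \emph{rigid} if $|\lambda_j-\gamma_j|\le N^{0.01-2/3}\hat\jmath^{-1/3}$ for all $j$. By Lemma~\ref{lem:rigid}, this fails with probability smaller than any power of $N$. All quantities that we restrict to this event have moments of polynomial size, so we discard its complement without further comment. The lemma also gives $\max_j|\lambda_j-\gamma_j|=N^{-2/3}O_*(1)$.

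We next turn to spherical integrals. For $\lambda\in\R^N$, $\theta>0$ and $z>\max_j\lambda_j$, define
\[
I_\lambda(\theta)=\int e^{\frac{N\theta}2\sum_j\lambda_je_j^2}\,de,\qquad
\Phi_{\lambda,\theta}(z)=\frac N2(\theta z-1-\log\theta)-\frac12\sum_j\log(z-\lambda_j),
\]
where $de$ is the uniform probability measure on the unit sphere. The spherical free energy is $\Fs=\log I_\lambda(\beta)$. As observed by Comets \cite{Com}, $\bE e^F=e^{\Fs}$. Part (b) below is the contour formula of \cite{BL} in probabilistic form.

\begin{lemma}\label{lem:sph}
Let $p_z$ be the density of $\sum_jg_j^2/(z-\lambda_j)$, with $g_j$ independent standard Gaussians.
\begin{enumerate}
\item[(a)] $\log I_\lambda(\theta)\le\Phi_{\lambda,\theta}(z)$.
\item[(b)] $\log I_\lambda(\theta)=c_N+\Phi_{\lambda,\theta}(z)+\log(\theta p_z(N\theta))$, where $c_N=\frac12\log N+O(1)$ depends only on $N$.
\item[(c)] For any $a_j>0$, the density of $\sum_jg_j^2/a_j$ at its mean is at least $c(\sum_ja_j^{-2})^{-1/2}$.
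\end{enumerate}
\end{lemma}

\begin{proof}
Polar coordinates in a Gaussian integral give $\int(\sum_j(z-\lambda_j)e_j^2)^{-N/2}de=\prod_j(z-\lambda_j)^{-1/2}$. Combining this with $\theta x\ge1+\log(\theta x)$ gives (a). Polar coordinates also give
\[
p_z(N\theta)=\frac{(N\theta)^{N/2-1}}{2^{N/2}\Gamma(N/2)}\,e^{-N\theta z/2}\,I_\lambda(\theta)\prod_j(z-\lambda_j)^{1/2},
\]
and (b) follows from Stirling's formula. For (c), the standardized sum has fourth moment at most $15$, so it lies in each of $[0,C]$ and $[-C,0]$ with probability at least $c$. A sum of independent gamma variables is self-decomposable, hence unimodal \cite{Yam}. Its density at the mean therefore dominates the density on one of these two intervals.
\end{proof}

Put $z_0=2+2N^{0.01-2/3}$. Let $f(\theta)=\theta^2/4$ for $\theta\le1$, and $f(\theta)=\theta-\frac12\log\theta-\frac34$ for $\theta\ge1$.

\begin{lemma}\label{lem:value}
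If $\lambda$ is rigid and $0\le\theta\le5$, then
\[
|\log I_\lambda(\theta)-Nf(\theta)|\le C\bigl(N^{0.35}(\theta-1)_++N^{0.02}\bigr).
\]
For $1\le\theta\le5$ the same bound holds for $|\Phi_{\lambda,\theta}(z_0)-Nf(\theta)|$.
\end{lemma}

\begin{proof}
The minimizer of $\Phi=\Phi_{\lambda,\theta}$ satisfies $\sum_j(z-\lambda_j)^{-1}=N\theta$, so Lemma~\ref{lem:sph} gives $\log I_\lambda(\theta)=\min\Phi+O(\log N)$. Let $N\varphi$ be obtained from $\Phi$ by replacing the empirical law with the semicircle law. Then $\varphi'=(\theta-m)/2$ and $\min_{z\ge2}\varphi=f(\theta)$, and the minimum is at $z=2$ if $\theta\ge1$. Rigidity gives $|\Phi-N\varphi|\le CN^{0.01}\log N$ on $[z_0,\infty)$, and $s(z_0)\ge1-CN^{0.01-1/3}$. Hence $\Phi'$ on $(\lambda_1,z_0]$ and $N\varphi'$ on $[2,z_0]$ are both at most $N(\theta-1)_++CN^{0.01+2/3}$. These intervals have length $O(N^{0.01-2/3})$. Restricting either minimum to $z\ge z_0$ thus changes it by at most the stated error, and both claims follow.
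\end{proof}

\subsection{Fluctuations due to the eigenvectors}\label{sub:vec}

In this subsection we assume that
\begin{equation}\label{eq:tau}
N^{-0.27}\le\tau\to0,\qquad|\beta-1|\le\tau.
\end{equation}
The exponent $0.27$ is chosen slightly larger than $1/4$ and has no other significance. Set
\[
\Xi=e^{F-\Fs},\qquad M=\la\sigma\sigma^\T\ra,\qquad R_{kl}=N^{-1}\sigma^k\cdot\sigma^l,\qquad R=R_{12},
\]
where $\sigma^1,\sigma^2,\dots$ are replicas. Note that $\bE\,\Xi=1$ and $\|M\|_F=N\la R^2\ra^{1/2}$.

The next proposition starts from the reweighted second moment of Du and Huang \cite{DH}, and uses a reduction to rank one as in \cite{CLSX}. The passage from a second moment to a lower tail adapts an argument of Talagrand \cite[Section~2.2]{Tal03} to $SO(N)$.

\begin{proposition}\label{prop:apriori}
For every rigid $\lambda$ and every $p\ge1$,
\[
\bE\,\Xi^2\le Ce^{CN\tau^4},\qquad0\le\Fs-\bE F\le CN\tau^{3.1},\qquad\bE\la|R|^p\ra\le C_p\tau^p.
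\]
\end{proposition}

\begin{proof}
\emph{Step 1: atypical pairs.} Since $(\theta^2/4-f)'=(\theta-1)_+^2/(2\theta)$, Lemma~\ref{lem:value} gives, for $\theta\le5$,
\begin{equation}\label{eq:crude}
\log I_\lambda(\theta)\le N\Bigl(\frac{\theta^2}4-\frac{(\theta-1)_+^3}{60}+\tau^3\Bigr),\qquad
\Fs\ge N\Bigl(\frac{\beta^2}4-\tau^3\Bigr).
\end{equation}
Let $\sigma^1,\sigma^2$ have overlap $q$, let $|t|\le\tau$, and put $\theta_\pm=(\beta\pm t)(1\pm q)$. If $e_\pm$ are the orthonormal vectors in the directions $\sigma^1\pm\sigma^2$, then
\begin{equation}\label{eq:pair}
\beta H(\sigma^1)+\beta H(\sigma^2)+t\,\sigma^1\cdot W\sigma^2=\frac N2\bigl(\theta_+\,e_+\cdot We_++\theta_-\,e_-\cdot We_-\bigr).
\end{equation}
Two independent uniform unit vectors are within $O(1/N)$ of their Gram--Schmidt pair with probability at least $cN^{-1/2}$, and this event is independent of that pair. So the $\bE$-expectation of the exponential of \eqref{eq:pair} is at most $C\sqrt N\,I_\lambda(\theta_+)I_\lambda(\theta_-)$. Two uniform points of the cube have overlap $q$ with probability at most $e^{-Nq^2/2}$. With \eqref{eq:crude} we obtain
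\begin{multline*}
\frac1N\log\bE\Bigl[\Xi^2\bigl\la\1_{\{R=q\}}e^{t\sigma^1\cdot(W-2)\sigma^2}\bigr\ra\Bigr]\\
\le\frac{\beta^2-1}2q^2+2(\beta-1)tq+t^2-\frac{(\max\theta_\pm-1)_+^3}{60}+5\tau^3.
\end{multline*}
For $t=0$ and $|q|>A\tau$, with $A$ a large constant, the right side is at most $-10\tau^3$. For $t=\pm\tau^{3/2}$ and $|q|\le A\tau$ it is at most $C\tau^3$. By Markov's inequality, for a large constant $A'$,
\begin{equation}\label{eq:bad}
\bE\bigl[\Xi^2\la\1_{\mathcal B}\ra\bigr]\le e^{-9N\tau^3},\qquad
\mathcal B=\{|R|>A\tau\}\cup\{|\sigma^1\cdot(W-2)\sigma^2|>A'N\tau^{3/2}\}.
\end{equation}

\emph{Step 2: the second moment.} Let $J(q)=e^{-2\Fs}\,\bE e^{\beta H(\sigma^1)+\beta H(\sigma^2)}$ for two vectors of length $\sqrt N$ with overlap $q\in[-1,1]$. By \eqref{eq:pair}, $\log J$ is $CN$-Lipschitz. Let $\rho(q)\asymp\sqrt N(1-q^2)^{(N-3)/2}$ be the overlap density on the sphere and $P(q)$ the overlap probability on the cube. Then $\int\rho J=1$ and $\bE\,\Xi^2=\sum_qP(q)J(q)$. For $|q|\le A\tau$ we have $P(q)\le CN^{-1/2}e^{-Nq^2/2}$, and hence
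\[
P(q)J(q)\le Ce^{CN\tau^4}\int_q^{q+2/N}\rho J.
\]
Summing over $q$ and using \eqref{eq:bad} proves the first claim.

\emph{Step 3: the lower tail.} Let $\mathcal A=\{U:\Xi\ge\frac12,\ \la\1_{\mathcal B}\ra\le N^{-2}\}$. The Paley--Zygmund inequality and \eqref{eq:bad} give $\bP(\mathcal A)\ge ce^{-CN\tau^4}$. By (R4), outside an event of probability $e^{-\log^2N}$, a Haar matrix $U'$ can be written as $U'=U+E$ with $U\in\mathcal A$ and
\[
\|E\|_F\le C(\tau^2+N^{-1/2}\log N)\le C\tau^{1.85}.
\]
Put $B=(z_0-\diag(\lambda))^{1/2}$, so that $2H(\sigma)=Nz_0-|BU^\T\sigma|^2$. At $U\in\mathcal A$ we have $\|M\|_F\le CN\tau$ and
\[
\|BU^\T M\|_F^2=\bigl\la(\sigma^1\cdot\sigma^2)\,\bigl(\sigma^1\cdot(z_0-W)\sigma^2\bigr)\bigr\ra\le CN^2\tau^{5/2}.
\]
Jensen's inequality for the Gibbs measure at $U$ now gives
\[
F(U')-F(U)\ge-\beta\Tr(EB^2U^\T M)-\frac\beta2\Tr(EB^2E^\T M)\ge-CN\tau^{1.85+1.25}.
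\]
Thus $\bP(\log\Xi<-CN\tau^{3.1})\le e^{-\log^2N}$. Since $|\log\Xi|\le CN$ and $\bE\,\Xi=1$, the second claim follows. Combining this tail bound with \eqref{eq:bad} gives $\bE\la\1_{\{|R|>A\tau\}}\ra\le2e^{-\log^2N}$, which proves the third.
\end{proof}

For $i\ne j$, let $\partial_{ij}$ be the derivative along the rotation of the pair $(u_i,u_j)$ at unit angular speed. Put $|\nabla F|^2=\sum_{i<j}(\partial_{ij}F)^2$ and $\Delta=\sum_{i<j}\partial_{ij}^2$. Both are unchanged if we use instead the rotations in the coordinate planes of any orthonormal basis. On functions of one column of $U$, or of $U^\T e$ for a fixed unit vector $e$, the operator $\Delta$ acts as the spherical Laplacian.

\begin{proposition}\label{prop:dirichlet}
We have $\E|\nabla F|^2\le CN^2\tau^4$. Consequently, $\E\Var(F\mid\lambda)\le CN\tau^4$.
\end{proposition}

\begin{proof}
Write
\[
q_2=\E\la R^2\ra,\quad q_3=\E\la R_{12}R_{13}R_{23}\ra,\quad q_4=\E\la R^4\ra,\quad q_{22}=\E\la R_{12}^2R_{13}^2\ra,
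\]
and $e=\sigma/\sqrt N$. We have $|\nabla H|^2=N^2(|We|^2-(e\cdot We)^2)$ and $\Delta H=N\Tr W-N^2e\cdot We$. Since $\bE\Delta F=0$,
\[
\E|\nabla F|^2=\E\bigl[e^{-F}\Delta e^F\bigr]=N^2\beta^2\,\E\bigl\la|We|^2-(e\cdot We)^2\bigr\ra-N^2\beta\,\E\la e\cdot We\ra.
\]
For symmetric $A$ we have $\E[\Tr(AW)g(W)]=\frac2N\E D_Ag$, where $D_A$ is the directional derivative. The Gibbs weight $p$ of $\sigma$ satisfies $D_Ap=\frac{\beta N}2(e\cdot Ae-\la e\cdot Ae\ra)p$. Using this once or twice gives
\begin{align*}
\E\la e\cdot We\ra&=\beta(1-q_2),\\
\E\la|We|^2\ra&=1+N^{-1}+\beta^2(1-3q_2+2q_3),\\
\E\la(e\cdot We)^2\ra&=2N^{-1}+\beta^2(1-2q_2+2q_{22}-q_4).
\end{align*}
Therefore
\begin{equation}\label{eq:dir}
\frac{\E|\nabla F|^2}{N^2\beta^2}=-\Bigl[\frac1N+(\beta^2-1)q_2-2\beta^2q_3\Bigr]+\beta^2(q_4-2q_{22}).
\end{equation}

We estimate the bracket by the cavity method \cite[Section~1.6]{Tal11}. Let $\nu_t$ be the average $\E\la\cdot\ra$ when the couplings of the last spin are multiplied by $\sqrt t$. Put $\epsilon_k=\sigma^k_N$ and $r_{kl}=R_{kl}-\epsilon_k\epsilon_l/N$. For a function $g$ of $n$ replicas,
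\[
\nu_t'(g)=\beta^2\nu_t\Bigl(g\Bigl[\sum_{k<l\le n}\epsilon_k\epsilon_lr_{kl}-n\sum_{k\le n}\epsilon_k\epsilon_{n+1}r_{k,n+1}+\frac{n(n+1)}2\epsilon_{n+1}\epsilon_{n+2}r_{n+1,n+2}\Bigr]\Bigr).
\]
In particular, $\nu_t(g)\le C\nu_1(g)$ for $g\ge0$. Under $\nu_0$ the $\epsilon_k$ are independent uniform signs, independent of the other spins. For $g=\epsilon_1\epsilon_2r_{12}$ this gives
\[
\nu_0(g)=0,\qquad\nu_0'(g)=\beta^2\nu_0(r_{12}^2),\qquad\nu_0''(g)=-4\beta^4\nu_0(r_{12}r_{13}r_{23}).
\]
Since $q_2\ge1/N$, we have $N^{-2}\le q_2/N\le q_2^2\le q_4$. So H\"older's inequality gives $|\nu_t'''(g)|\le Cq_4$. The same bound holds for the second derivative of $\nu_t(r_{12}^2)$, whose first derivative vanishes at $0$, and for the first derivative of $\nu_t(r_{12}r_{13}r_{23})$. Replacing $r$ by $R$ in these two averages costs $O(q_2/N)$. By symmetry among the sites, $q_2=N^{-1}+\nu_1(g)$, and Taylor's formula yields
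\[
q_2=N^{-1}+\beta^2q_2-2\beta^4q_3+O(q_4).
\]
The bracket in \eqref{eq:dir} is thus $2\beta^2(\beta^2-1)q_3+O(q_4)$, which is $O(\tau^4)$ by Proposition~\ref{prop:apriori}. This proves the first claim, and (R4) gives the second.
\end{proof}

\begin{corollary}\label{cor:compare}
If $|\beta-1|\le N^{-0.27}$, then $\|F-\Fs\|_2\le CN^{-0.04}$.
\end{corollary}

\begin{proof}
Take $\tau=N^{-0.27}$, so that $N\tau^4=N^{-0.08}$ and $\bE\,\Xi^2\le C$ for rigid $\lambda$. Since $\bE\,\Xi=1$, we have $\bE[\Xi\log\Xi]\ge0$, and hence
\[
0\le\Fs-\bE F\le\bE[\Xi(F-\bE F)]\le C\Var(F\mid\lambda)^{1/2}.
\]
Now apply Proposition~\ref{prop:dirichlet}.
\end{proof}

\subsection{The spherical variance}\label{sub:sph}

Here $b=b_N$ is bounded below and $\beta\le2$, and all bounds are uniform in this range. As in \cite{Lan,JKOP}, we split $\Fs$ into a log-determinant and an edge term. We need their variances and covariance up to $o(1)$.

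The function $G$ decreases from $+\infty$ to $-N^{1/3}$ on $(\chi_1,\infty)$. Let $w_*>\chi_1$ solve $G(w_*)=b$, and put $a_j=w_*-\chi_j$. Define
\[
\psi(w)=-\frac12\re\int_i^wG(x)\,dx,\qquad
\phi(t)=\prod_j\Bigl(1+\frac{it}{a_j}\Bigr)^{-1/2}e^{it/(2a_j)},\qquad
\pi_*=\frac1{4\pi}\int_\R\phi(t)\,dt.
\]
By Fourier inversion, $\pi_*$ is the density of $\sum_jg_j^2/a_j$ at its mean. Lemma~\ref{lem:sph}(b) at $z=2+N^{-2/3}w_*$ shows that, up to a deterministic constant, $\Fs=L+Y$, where
\begin{equation}\label{eq:LY}
L=-\frac12\sum_j\log|i-\chi_j|,\qquad Y=\frac{bw_*}2+\psi(w_*)+\log\pi_*.
\end{equation}
Again up to a constant,
\begin{equation}\label{eq:L}
L=-\frac12\int_1^\infty\im S(iT)\,dT.
\end{equation}

\begin{lemma}\label{lem:Y}
We have $w_*=O_*(1)$ and $a_1^{-1}=(1+|b|)O_*(1)$. Moreover,
\[
Y=\tfrac12b\chi_1+\log(2+|b|)\,O_*(1),\qquad\sum_j|\partial_{\chi_j}Y|=(1+|b|)^2O_*(1).
\]
\end{lemma}

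\begin{proof}
Put $w_1=\chi_1+1$. If $x$ is at distance at least one from all the $\chi_j$, then
\[
|G(x)-G(i)|+|G'(x)|\le2(1+|x-i|)^2\sum_j(1+\chi_j^2)^{-1}.
\]
Following the path $i\to w_1+i\to w_1$, we find that $G(w_1)$, $G'(w_1)$ and $\psi(w_1)$ are $O_*(1)$.

Let $1\le T\le N^{2/3}$ and suppose that $w_1\le T/2$. Then
\[
G(T)\le G(w_1)-\frac T2\sum_j(T-\chi_j)^{-2}\le G(w_1)+\frac14\im G(iT)\le G(w_1)-c\sqrt T+|S(iT)|.
\]
Since $w_*>T$ forces $G(T)>b$, we get $\Pbb(w_*>T)\le C_pT^{-p}$ for every $p$. Also $\chi_1<w_*\le\chi_1+N^{2/3}/\beta$, so $w_*=O_*(1)$.

If $a_1<1$, then $b-G(w_1)=G(w_*)-G(w_1)\ge a_1^{-1}-1$, which bounds $a_1^{-1}$. Since $a_j\ge\min(a_1,1)(w_1-\chi_j)$, it follows that
\[
\Sigma:=\Bigl(\sum_ja_j^{-2}\Bigr)^{1/2}=(1+|b|)O_*(1).
\]
We have $|\phi(t)|\le(1+t^2/a_5^2)^{-5/4}$ and $a_5=O_*(1)$. With Lemma~\ref{lem:sph}(c), this gives $c/\Sigma\le\pi_*\le Ca_5$. Hence $\log\pi_*=\log(2+|b|)O_*(1)$.

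The convex function $\Theta(w)=bw/2+\psi(w)$ is minimized at $w_*$. The tangent to $\psi$ at $w_1$ and the bound $ba_1\ge-Ca_1$ give $\Theta(w_*)\ge b\chi_1/2+O_*(1)$. For $0<x\le1$ we have $G(\chi_1+x)\le G(w_1)+|G'(w_1)|/x$. Integrating this inequality gives
\[
\Theta(w_*)\le\Theta\bigl(\chi_1+(2+|b|)^{-1}\bigr)\le\tfrac12b\chi_1+\log(2+|b|)O_*(1).
\]
This proves the estimate for $Y$.

Finally, Lemma~\ref{lem:sph}(b) and Fourier inversion show that $e^{\Fs}$ is a constant multiple of the integral of $e^{N^{1/3}\beta x/2}\prod_j(x-\chi_j)^{-1/2}$ over any vertical line to the right of $\chi_1$. Differentiating with the line $\re x=w_*$ held fixed gives
\[
\partial_{\chi_j}Y=\frac1{8\pi\pi_*}\int_\R\phi(t)\Bigl[\frac1{a_j+it}-\re\frac1{i-\chi_j}\Bigr]dt.
\]
The bracket is at most $(1+|w_*|+|t|)/(a_j|i-\chi_j|)$ in modulus. By the Cauchy--Schwarz inequality, the sum over $j$ is at most $\Sigma^2O_*(1)$.
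\end{proof}

We now describe the limiting objects. With $(\xi_j)$ as in (R3), let
\begin{equation}\label{eq:Glim}
\mathcal G(w)=\lim_{T\to\infty}\Bigl[\sum_j\Bigl(\frac1{w-\xi_j}-\frac1{iT-\xi_j}\Bigr)-\sqrt{iT}\Bigr].
\end{equation}
Define $\mathcal Y_b$ as $Y$ was defined in \eqref{eq:LY}, with $(\xi,\mathcal G)$ in place of $(\chi,G)$. Put
\[
\Gamma(w,w')=\frac1{2\sqrt w\sqrt{w'}(\sqrt w+\sqrt{w'})^2},\qquad
\Gamma_0(T,T')=\frac12\re\bigl[\Gamma(iT,-iT')-\Gamma(iT,iT')\bigr],
\]
and
\begin{equation}\label{eq:V}
\begin{split}
V(b)={}&-\frac38\log2+\frac14\int_1^\infty\!\!\int_1^\infty\Bigl[\Cov\bigl(\im\mathcal G(iT),\im\mathcal G(iT')\bigr)-\Gamma_0(T,T')\Bigr]dT\,dT'\\
&+\Var\mathcal Y_b-\int_1^\infty\Cov\bigl(\im\mathcal G(iT),\mathcal Y_b\bigr)\,dT.
\end{split}
\end{equation}
The next proof shows that \eqref{eq:Glim} converges in probability and that the integrals converge absolutely.

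\begin{proposition}\label{prop:sphvar}
If $b_N\to b\in\R$, then $\Var\Fs=\frac16\log N+V(b)+o(1)$. For $2\le b_N\le N^{1/3}$,
\[
\Var\Fs=\tfrac16\log N+\tfrac14b_N^2\Var\chi_1+O(b_N\log b_N),\qquad
\Var\bigl(\Fs-\tfrac12b_N\chi_1\bigr)=O(\log N+\log^2b_N).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: convergence at the edge.} Suppose that $b_N\to b$. We have $\sum_{|\chi_j|>T}\chi_j^{-2}\le-2\im G(iT)/T$, whose mean is $O(T^{-1/2})$ for $T\ge1$. With (R3), this shows that the vector $((i-\chi_j)^{-1})_j$ is tight in $\ell^2$. The variables $G(i)$, $w_*$ and $a_1^{-1}$ are tight as well. Along a subsequence, we may couple them so that all of them converge almost surely. The identity
\[
G(w)=G(i)+(i-w)\sum_j\frac1{(w-\chi_j)(i-\chi_j)}
\]
shows that $G$ converges locally uniformly away from the points $\xi_j$. Its limit $\mathcal G$ satisfies $\|\mathcal G(iT)+\sqrt{iT}\|_2\le C/T$, by \eqref{eq:S} and Fatou's lemma. Hence $\mathcal G$ is given by \eqref{eq:Glim}, whatever the subsequence. It is strictly decreasing on $(\xi_1,\infty)$, so $w_*$ converges to the unique root of $\mathcal G=b$ there. The function $\phi$ converges pointwise and is dominated, and Lemma~\ref{lem:sph}(c) keeps $\pi_*$ away from zero. Thus $(G,Y)\to(\mathcal G,\mathcal Y_b)$ in law. By \eqref{eq:S} and Lemma~\ref{lem:Y}, the joint moments of $Y$, $G(iT)$ and $G(iT')$ converge.

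\emph{Step 2: the cross term.} In the variable $w$, the loop equation \eqref{eq:loop} reads
\begin{equation}\label{eq:loop2}
N^{1/3}\sqrt{z^2-4}\,\Cov(S(w),Y)=\Cov(S(w)^2-S'(w),Y)+2\,\E\sum_j\frac{\partial_{\chi_j}Y}{w-\chi_j},
\end{equation}
where $\Cov$ is bilinear. At $w=\pm iT$ the prefactor has modulus at least $2\sqrt T$. By \eqref{eq:S} and Lemma~\ref{lem:Y}, for $T\ge1$,
\[
|\Cov(S(iT),Y)|\le C\min\bigl\{(1+|b_N|)T^{-1},\ (1+|b_N|)^2T^{-3/2}\bigr\}.
\]
In view of \eqref{eq:L}, we get $\Cov(L,Y)=O(b_N\log b_N)$ for $b_N\ge2$. If $b_N\to b$, dominated convergence shows that $\Var Y+2\Cov(L,Y)$ tends to the second line of \eqref{eq:V}.

\emph{Step 3: the log-determinant.} Let $w=\pm iT$ and $w'=\pm iT'$, with independent signs and $T\ge T'\ge1$. Apply \eqref{eq:loop2} with $S(w')$ in place of $Y$. The sum on the right is then the divided difference $G[w,w',w']$. By \eqref{eq:S}, $\|S[w,w',w']\|_1\le CT^{-1}T'^{-2}$. For the semicircle part, the relation $z=m+1/m$ gives
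\[
\frac{2m[z,z',z']}{\sqrt{z^2-4}}=-2\,\partial_z\partial_{z'}\log\bigl(1-m(z)m(z')\bigr).
\]
Therefore
\[
\Cov(S(w),S(w'))=-2\,\partial_w\partial_{w'}\log\bigl(1-m(z)m(z')\bigr)+O(T^{-3/2}T'^{-2}).
\]
The main term is symmetric and tends to $\Gamma(w,w')$. The error bound is integrable over $T\ge T'\ge1$. Insert this formula into the variance of \eqref{eq:L}. By dominated convergence, the contribution of the error tends to the double integral in \eqref{eq:V}. The main term integrates exactly. With $m_0=m(2+iN^{-2/3})=1-e^{i\pi/4}N^{-1/3}+O(N^{-2/3})$, it contributes
\[
-\tfrac14\log|1-m_0^2|-\tfrac14\log(1-|m_0|^2)=\tfrac16\log N-\tfrac38\log2+o(1).
\]
This proves the first claim. The other two follow from $\Var L=\frac16\log N+O(1)$, Step~2 and Lemma~\ref{lem:Y}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:var} for $|\beta-1|\le N^{-0.27}$]
By Corollary~\ref{cor:compare},
\[
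|\Var F-\Var\Fs|\le CN^{-0.04}\bigl(\sqrt{\log N}+|b_N|\bigr).
\]
Also $\Var\chi_1\to v$, by (R3) and Lemma~\ref{lem:rigid}. Part (i), and part (ii) in this range, now follow from Proposition~\ref{prop:sphvar} and Corollary~\ref{cor:compare}.
\end{proof}

\subsection{Condensation on the top eigenvector}\label{sub:cond}

From now on $\beta=1+\tau$, with $\tau$ as in \eqref{eq:tau}. Thus $b_N=N^{1/3}\tau\ge N^{0.06}$. Put
\[
\Psi(\lambda)=\bE F,\qquad x_j=\sigma\cdot u_j,\qquad\mu_j=\bE\la x_j^2\ra,\qquad K=\lfloor N\tau^{3.09}\rfloor.
\]
The function $\Psi$ is convex on $\R^N$, and $\partial_{\lambda_j}\Psi=\beta\mu_j/2$. We first find the total mass on the top $K$ eigenvectors.

\begin{lemma}\label{lem:mass}
For rigid $\lambda$ and $\lambda'$,
\[
\sum_{j\le K}\mu_j=(1+O(\tau^{0.03}))N\tau,\qquad
\sum_{j>K}\mu_j|\lambda_j-\lambda_j'|\le C\bigl(N^{0.02}+N\tau^{1.04}\max_j|\lambda_j-\lambda_j'|\bigr).
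\]
\end{lemma}

\begin{proof}
Proposition~\ref{prop:apriori} and Lemma~\ref{lem:value} give $\Psi(\lambda)\ge\Phi_{\lambda,\beta}(z_0)-CN\tau^{3.1}$. Jensen's inequality and Lemma~\ref{lem:sph}(a) give $\Psi(\lambda+d)\le\Phi_{\lambda+d,\beta}(z)$ for every $d\in\R^N$ and $z>\max_j(\lambda_j+d_j)$. By convexity,
\begin{equation}\label{eq:tangent}
\frac\beta2\sum_jd_j\mu_j\le\Phi_{\lambda+d,\beta}(z)-\Phi_{\lambda,\beta}(z_0)+CN\tau^{3.1}.
\end{equation}
Let $\eta=\tau^{2.06}$. Since $2-\gamma_K\sim(3\pi/2)^{2/3}\eta$, rigidity gives $z_0-\lambda_j\ge2\eta$ for $j>K$, as well as
\[
\sum_{j>K}(z_0-\lambda_j)^{-1}=N(1+O(\sqrt\eta)),\qquad\sum_{j>K}(z_0-\lambda_j)^{-2}=O(N/\sqrt\eta).
\]
Take $d_j=\pm\eta\1_{\{j\le K\}}$ and $z=z_0\pm\eta$. The right side of \eqref{eq:tangent} becomes
\[
\pm\frac{N\beta\eta}2-\frac12\sum_{j>K}\log\Bigl(1\pm\frac\eta{z_0-\lambda_j}\Bigr)+CN\tau^{3.1}=\pm\frac{N\tau\eta}2+O(N\tau^{3.09}).
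\]
Dividing by $\eta$ proves the first claim. For the second, take $z=z_0$ and
\[
d_j=\eta\,\1_{\{j>K\}}\frac{|\lambda_j-\lambda_j'|}{\max_k|\lambda_k-\lambda_k'|}.
\]
The right side of \eqref{eq:tangent} is then at most $\sum_jd_j/(z_0-\lambda_j)+CN\tau^{3.1}$. It remains to note that $\sum_j|\lambda_j-\lambda_j'|/(z_0-\lambda_j)\le CN^{0.01}\log N$.
\end{proof}

Fix $\lambda$, and let $\|\cdot\|$ be the norm of $L^2(SO(N))$. Put
\[
D_i=\sum_{k\ne i}\|\partial_{ik}F\|^2,\qquad D=\bE|\nabla F|^2=\frac12\sum_iD_i.
\]
The next lemma controls a single rotation by the average over $N-2$ others. This gain of a factor $N$ is what allows us to reach the threshold.

\begin{lemma}\label{lem:comm}
Fix $i\ne j$, and let $F=\sum_{n\in\mathbb Z}F_{(n)}$ be the Fourier decomposition along the rotation of $(u_i,u_j)$. Then
\[
\sum_n|n|\,\|F_{(n)}\|^2\le\frac{D_i+D_j}{N-2}.
\]
\end{lemma}

\begin{proof}
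Let $k\notin\{i,j\}$. The operators $\partial_{ik},\partial_{jk}$ are skew-adjoint, and $[\partial_{ik},\partial_{jk}]=\pm\partial_{ij}$. Hence
\[
|n|\,\|F_{(n)}\|^2=\bigl|\bigl([\partial_{ik},\partial_{jk}]F_{(n)},F_{(n)}\bigr)\bigr|\le\|\partial_{ik}F_{(n)}\|^2+\|\partial_{jk}F_{(n)}\|^2.
\]
Since $\partial_{ik}^2+\partial_{jk}^2$ commutes with $\partial_{ij}$, the right sides sum over $n$ to $\|\partial_{ik}F\|^2+\|\partial_{jk}F\|^2$. Now average over $k$.
\end{proof}

For $\delta>0$, let $\Omega_\delta$ be the event that $\lambda$ is rigid and
\[
\lambda_{\lfloor j/2\rfloor}-\lambda_j\ge\delta(j/N)^{2/3}\qquad\text{for all }2\le j\le N/2.
\]
Using Lemma~\ref{lem:rigid} and a union bound for large $j$, and (R3) for bounded $j$, we see that $\liminf_N\Pbb(\Omega_\delta)\to1$ as $\delta\downarrow0$.

\begin{proposition}\label{prop:align}
On $\Omega_\delta$, for all integers $\ell\ge1$ and $k\ge2$,
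\[
\frac1{N\tau}\sum_{\ell<j\le K}\mu_j\le\frac C\delta\Bigl(\tau^{0.03}\log N+\frac{\sqrt{\log k}}{\ell^{1/7}}\cdot\frac{\sqrt D}{N\tau^2}\cdot\tau N^{1/6}\Bigr)+\frac Ck.
\]
\end{proposition}

\begin{proof}
Let $i<j$ and $\kappa=\beta(\lambda_i-\lambda_j)/2$. Let $h(\vartheta)$ be the change in $F$ when $(u_i,u_j)$ is rotated by the angle $\vartheta$. Then
\[
e^{h(\vartheta)}=\bigl\la\exp\bigl(\kappa x_j^2-\kappa(x_j\cos\vartheta-x_i\sin\vartheta)^2\bigr)\bigr\ra.
\]
Since $x_i^2+x_j^2\le N$ and $\kappa\le C$, the average of the right side over $\vartheta$ is at least $cN^{-1/2}\la e^{\kappa x_j^2}\ra$. Therefore
\[
\kappa\la x_j^2\ra\le\max_\vartheta h(\vartheta)+C\log N\le2\sum_{n\ne0}|F_{(n)}|+C\log N.
\]
Take $\bE$, and split the sum at $|n|=k^2j^4$. For the low frequencies use the Cauchy--Schwarz inequality and Lemma~\ref{lem:comm}. For the high frequencies use the Cauchy--Schwarz inequality and
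\[
\Bigl(\sum_nn^2\|F_{(n)}\|^2\Bigr)^{1/2}=\|\partial_{ij}F\|=2\kappa\,\|\la x_ix_j\ra\|\le C\kappa N\tau,
\]
which follows from $|\la x_ix_j\ra|\le\|M\|_F$ and Proposition~\ref{prop:apriori}. This gives
\[
\mu_j\le\frac C\kappa\Bigl(\log N+\sqrt{\log(kj)\,(D_i+D_j)/N}\Bigr)+\frac{CN\tau}{kj^2}.
\]
Choose $i\le j/2$ with $D_i\le6D/j$. Then $\kappa\ge\delta(j/N)^{2/3}/2$. We now sum over $\ell<j\le K$, using $N^{2/3}K^{1/3}\le N\tau^{1.03}$ and
\[
\sum_{j>\ell}j^{-2/3}\sqrt{\log(kj)}\,\Bigl(\sqrt{D/j}+\sqrt{D_j}\Bigr)\le C\ell^{-1/7}\sqrt{D\log k}.
\]
The part involving $D_j$ is bounded by the Cauchy--Schwarz inequality, since $\sum_jD_j=2D$.
\end{proof}

To pass from the masses $\mu_j$ to fluctuations, let $\lambda'$ be an independent copy of $\lambda$, and fix $\iota\in\{0,1\}$. Convexity gives $\Psi(\lambda)-\Psi(\lambda')\le\frac\beta2\sum_j\mu_j(\lambda_j-\lambda_j')$. The difference between the values of $\Psi-\frac\iota2N\tau\lambda_1$ at $\lambda$ and $\lambda'$ is a symmetric variable, so the second moment of its positive part equals the variance of this function. By Lemma~\ref{lem:mass}, the indices $j>K$ contribute $o(b_N)$ in $L^2$. Hence
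\begin{equation}\label{eq:convex}
\Var\Bigl(\Psi-\frac\iota2b_N\chi_1\Bigr)^{1/2}\le\Bigl\|\sum_{j\le K}\bigl|\beta\mu_j-\iota N\tau\1_{\{j=1\}}\bigr|\,|\lambda_j-\lambda_j'|\Bigr\|_2+o(b_N).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:var}(ii) for $\tau\ge N^{-0.27}$, and of Theorem~\ref{thm:sharp}(i)]
Let $\tau N^{1/6}\to0$. By Proposition~\ref{prop:dirichlet}, $\sqrt D/(N\tau^2)$ is tight. Apply Proposition~\ref{prop:align} with $\ell=1$, letting first $N\to\infty$, then $k\to\infty$ and $\delta\downarrow0$. With Lemma~\ref{lem:mass}, this shows that
\[
\frac1{N\tau}\sum_{2\le j\le K}\mu_j\to0,\qquad\frac{\mu_1}{N\tau}\to1
\]
in probability. These ratios are bounded for rigid $\lambda$, so they converge in every $L^p$. This proves Theorem~\ref{thm:sharp}(i).

Since $\max_j|\lambda_j-\lambda_j'|=N^{-2/3}O_*(1)$, H\"older's inequality and \eqref{eq:convex} with $\iota=1$ give $\Var(\Psi-\frac12b_N\chi_1)=o(b_N^2)$. By Proposition~\ref{prop:dirichlet},
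\[
\E\Var(F\mid\lambda)\le CN\tau^4=Cb_N^2(\tau N^{1/6})^2=o(b_N^2).
\]
Thus $\Var(F-\frac12b_N\chi_1)=o(b_N^2)$. As $\log N=o(b_N^2)$ in this range, Theorem~\ref{thm:var}(ii) follows. A general sequence $\beta$ is handled by splitting it according to the two ranges.
\end{proof}

For every $\tau$ as in \eqref{eq:tau}, inequality \eqref{eq:convex} with $\iota=0$ gives $\Var\Psi\le Cb_N^2$. Consequently
\begin{equation}\label{eq:upper}
\Var F\le C(b_N^2+N\tau^4).
\end{equation}

\subsection{Sharpness of the threshold}\label{sub:sharp}

Put $y_j=x_j/\sqrt N$, and for a unit vector $u$ let $Q(u)=\sum_ku(k)^4$. Write $u^3$ for the vector $(u(k)^3)_k$. For a uniform unit vector, $\E Q=3/(N+2)$ and $|u^3|=N^{-1}O_*(1)$. The Poincar\'e inequality on the sphere then gives $\Var Q\le CN^{-3}$. The following identity uses the Ising constraint $\sigma_k^2=1$.

\begin{lemma}\label{lem:quartic}
Uniformly in $j$, we have $(N+2)\Cov(F,Q(u_j))=-2\,\E\la y_j^4\ra+O(\tau^{5/2})$.
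\end{lemma}

\begin{proof}
Write $u=u_j$ and $y=y_j$. Since $\Delta Q=12-4(N+2)Q$,
\begin{equation}\label{eq:Qeig}
\E[\nabla F\cdot\nabla Q]=4(N+2)\Cov(F,Q).
\end{equation}
Fix $\sigma$, and put $e=\sigma/\sqrt N$. Let $\nabla^\sigma$ and $\Delta^\sigma$ be the gradient and Laplacian along the maps $U\mapsto OU$, where $O$ is a rotation fixing $e$. These maps preserve $H(\sigma)$, so the Gibbs weight $p$ of $\sigma$ satisfies $\nabla^\sigma p=-p\nabla^\sigma F$. Integration by parts gives, for every smooth $g(U,\sigma)$,
\begin{equation}\label{eq:stab}
\E\la\Delta^\sigma g\ra=\E\la\nabla F\cdot\nabla^\sigma g\ra.
\end{equation}
Set $w=u-ye\in e^\perp$, $P_4=\sum_kw(k)^4$ and $P_3=\sum_kw(k)^3e(k)$. Because $e(k)^2=1/N$,
\[
Q=P_4+4yP_3+N^{-1}\bigl(6y^2|w|^2+y^4\bigr).
\]
On a homogeneous polynomial of degree $d$ in $w$, the operator $\Delta^\sigma$ acts as $|w|^2\Delta_{e^\perp}-d(d+N-3)$, where $\Delta_{e^\perp}$ is the Euclidean Laplacian of $e^\perp$. Hence
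\[
\Delta^\sigma P_4=12(1-N^{-1})|w|^4-4(N+1)P_4,\qquad\Delta^\sigma P_3=-3NP_3.
\]
Take $g=Q+\frac{4(N+4)}{3N}yP_3$. Using $|w|^2=1-y^2$, we find
\[
\Delta^\sigma g=12(1-N^{-1})|w|^4-4(N+1)(P_4+4yP_3)=12-8y^4-4(N+1)Q+O(N^{-1}).
\]
The left side of \eqref{eq:stab} is therefore $-8\,\E\la y^4\ra+O(N^{-1})$.

We compare the right side with \eqref{eq:Qeig}. The components of $\nabla Q-\nabla^\sigma Q$ come from rotations in the planes spanned by $e$ and a unit vector $e'\perp e$. Such a rotation moves $u$ with velocity $\pm(ye'-(e'\cdot u)e)$. Thus
\[
|\nabla Q-\nabla^\sigma Q|\le4|y||u^3|+4|u^3\cdot e|.
\]
Also $|\nabla^\sigma P_3|\le3(P_4/N)^{1/2}\le12|u^3|$, since $P_4\le8(Q+N^{-1})$ and $N^{-1}\le Q\le|u^3|$. For any vector $a$ not depending on $\sigma$, we have $\la(a\cdot e)^2\ra\le|a|^2\|M\|_F/N=|a|^2\la R^2\ra^{1/2}$. By H\"older's inequality and Propositions~\ref{prop:apriori} and~\ref{prop:dirichlet},
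\[
\bigl|\E\la\nabla F\cdot(\nabla^\sigma g-\nabla Q)\ra\bigr|\le C\,\E\bigl[|\nabla F|\,|u^3|\,\la R^2\ra^{1/4}\bigr]\le C\,N\tau^2\cdot N^{-1}\cdot\tau^{1/2}.
\]
Since $N^{-1}\le\tau^{5/2}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:var}(iii) and Theorem~\ref{thm:sharp}(ii)]
Let $\tau\asymp N^{-1/6}$, so that $b_N^2\asymp N\tau^4\asymp N^{1/3}$. The upper bounds follow from \eqref{eq:upper}.

For the lower bounds, choose in Proposition~\ref{prop:align} first $\delta$ small, then $k$ large, then $\ell$ large, all independent of $N$. We obtain $\sum_{\ell<j\le K}\mu_j\le N\tau/2$ with probability at least $3/4$. By Lemma~\ref{lem:mass}, $\sum_{j\le\ell}\E\la y_j^2\ra\ge\tau/4$. Hence $\E\la y_j^4\ra\ge c\tau^2$ for some $j\le\ell$. Since $Q(u_j)$ is independent of $\lambda$, Lemma~\ref{lem:quartic} gives
\[
\Var F\ge\E\Var(F\mid\lambda)\ge\frac{\Cov(F,Q(u_j))^2}{\Var Q}\ge cN\tau^4.\qedhere
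\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(iii) and of the final assertion]
Let $\tau N^{1/6}\to\infty$, and fix $i\ne j$. Let $F'$ and $M'$ be the values of $F$ and $M$ after rotating $(u_i,u_j)$ by $\pi/2$. Convexity of $F$ in $W$ gives
\[
|F-F'|\le\tfrac\beta2|\lambda_i-\lambda_j|\max(\|M\|_F,\|M'\|_F),
\]
so $\|F-F'\|_2\le C_{ij}N^{1/3}\tau$. The pairs $(F',Q(u_i))$ and $(F,Q(u_j))$ have the same law. By Lemma~\ref{lem:quartic},
\[
\bigl|\E\la y_i^4\ra-\E\la y_j^4\ra\bigr|\le CN\|F-F'\|_2(\Var Q)^{1/2}+C\tau^{5/2}\le C_{ij}\tau N^{-1/6}+C\tau^{5/2}=o(\tau^2).
\]
On the other hand, expanding $R=\sum_iy_i(\sigma^1)y_i(\sigma^2)$ shows that $\sum_i\la y_i^4\ra^2\le\la R^4\ra$. Thus $\sum_{i\le\ell}\E\la y_i^4\ra\le C\sqrt\ell\,\tau^2$ for every $\ell$. It follows that $\limsup_N\tau^{-2}\E\la y_j^4\ra\le C/\sqrt\ell$ for every $\ell$. Therefore $\E\mu_j=o(N\tau)$ for each fixed $j$.

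Now use \eqref{eq:convex} with $\iota=0$. For fixed $\ell$, the indices $j\le\ell$ contribute $o(b_N)$, because $\mu_j/(N\tau)$ is bounded for rigid $\lambda$ and tends to zero in probability. By Lemmas~\ref{lem:mass} and~\ref{lem:rigid}, the remaining indices contribute at most
\[
CN\tau\,\Bigl\|\max_{\ell<j\le K}|\lambda_j-\lambda_j'|\Bigr\|_2\le C\ell^{-1/4}b_N.
\]
Letting $\ell\to\infty$ gives $\Var\Psi=o(b_N^2)$, which completes the proof of (iii).

Finally,
\[
\Var\bigl(F-\tfrac12b_N\chi_1\bigr)=\E\Var(F\mid\lambda)+\Var\bigl(\Psi-\tfrac12b_N\chi_1\bigr).
\]
If $\tau=o(N^{-1/6})$, this is $o(b_N^2)$ by Theorem~\ref{thm:var}(ii). Otherwise we are in case (ii) or (iii) along a subsequence. In case (ii) the first term is at least $cb_N^2$. In case (iii) the second term is $(v/4+o(1))b_N^2$.
\end{proof}

\end{document}
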